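\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\req[1]{(\ref{#1})}
\newcommand\eps{\varepsilon}
\newcommand\E{{\sf E}}

\title{Distinct Elements with Deletions and Sliding Windows\\ in Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of bits needed to estimate, within a factor $1\pm\eps$, the number of distinct keys from $[n]$ in a data stream. For streams of insertions the answer is known. There are two standard models in which keys may also leave, and in both the upper and lower bounds have been separated by a factor that grows with $1/\eps$. We close both gaps.

For a sliding window of length $n$ and error probability $\delta$, we show that the space complexity is
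\[\Theta\left(\eps^{-2}\log(1/\delta)\log n+\eps^{-1}\log^2 n\right)\]
whenever $\eps^{-2}\log(1/\delta)$ is at most a small power of $n$. For constant $\delta$, this removes a factor $\log(1/\eps)\log\log n$ from the first term in the bound of Braverman et al. The same tight bound holds for the frequency moment $F_p$ for every fixed $0<p<1$.

For streams with arbitrary deletions and multiplicities bounded by $M$, we use $O(\eps^{-2}\log n\log\log M)$ bits for constant $\delta$. This removes the term $\eps^{-2}\log n\log(1/\eps)$ from the bound of Kane, Nelson, and Woodruff, and it meets the lower bound of Woodruff and Yang.

Our sketches store geometrically fewer samples at geometrically higher precision. The analysis follows Thorup's treatment of bottom-$k$ and priority sampling: estimates made at thresholds that depend on the sample are reduced, by a union bound over layers, to sampling with fixed thresholds.
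\end{abstract}

\section{Introduction}

Counting the distinct keys in a stream is one of the oldest problems in sketching, going back to Flajolet and Martin \cite{FM85}. The keys come from $[n]=\{1,\ldots,n\}$. After one pass, we must report their number $D$ within a factor $1\pm\eps$, failing with probability at most $\delta$. The cost is the number of bits of memory, including the bits that describe the hash functions.

When keys only arrive, the problem is solved. Following \cite{AMS99,BJKST02} and others, Kane, Nelson, and Woodruff \cite{KNW10} obtained the optimal $O(\eps^{-2}+\log n)$ bits for constant $\delta$. B{\l}asiok \cite{Bla18} obtained $O(\eps^{-2}\log(1/\delta)+\log n)$ bits, which is optimal by \cite{AMS99,JW13}. Often, however, keys also leave the set that we want to count. A router may care only about recent traffic, and a database must follow the removal of rows. These two situations have separate models.

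\paragraph{Sliding windows}
In the sliding window model of Datar et al.~\cite{DGIM02}, we count the distinct keys among the last $n$ arrivals. Gibbons and Tirthapura \cite{GT02} used $O(\eps^{-2}\log(1/\delta)\log^2n)$ bits. For constant $\delta$, Braverman, Grigorescu, Lang, Woodruff, and Zhou \cite{BGLWZ18} proved the bounds
\[O\left(\eps^{-2}\log n\,\log(1/\eps)\log\log n+\eps^{-1}\log^2n\right)
\quad\textnormal{and}\quad
\Omega\left(\eps^{-2}\log n+\eps^{-1}\log^2n\right).\]
The number of distinct keys is the case $p=0$ of the moment $F_p=\sum_a f_a^p$, where the sum is over the keys $a$ in the window and $f_a$ is the number of occurrences of $a$. For $0<p\leq 2$, Woodruff and Zhou \cite{WZ21} estimate $F_p$ with $\eps^{-2}\log^3n$ bits, up to factors polynomial in $\log(1/\eps)$ and $\log\log n$. Sharper bounds for $1<p\leq2$ are given in \cite{FSW25}.

\paragraph{Deletions}
In the turnstile model, each update adds a positive or negative integer to one coordinate of a vector $x\in\mathbb Z^n$, and $D$ is the number of non-zero coordinates \cite{CDIM03}. Let $M\geq4$ bound the absolute values of the coordinates. The papers cited here take $M$ to be the length of the stream times the magnitude of the largest update. For constant $\delta$, Kane, Nelson, and Woodruff \cite{KNW10} used
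\[O\left(\eps^{-2}\log n\,(\log(1/\eps)+\log\log M)\right)\]
bits. Woodruff and Yang \cite{WY19} proved a lower bound of $\Omega(\eps^{-2}\log n\log\log M)$ for sufficiently long streams and for $\eps$ down to an inverse polynomial in $n$. The two bounds agree only when $1/\eps$ is polylogarithmic in $M$.

To our knowledge, the bounds above are the best previous ones in both models.

\paragraph{Results}
We show that in both models the lower bound is the truth. For sliding windows, we use
\begin{equation}\label{eq:window-space}
O\left(\eps^{-2}\log(1/\delta)\log n+\eps^{-1}\log^2n\right)
\end{equation}
bits (Theorem \ref{thm:window}). The window length may be any number up to $n$, chosen at query time. The second term does not depend on $\delta$, so the bound is better than what we would get from a median of independent copies. It extends to $F_p$ for every fixed $0<p<1$ (Theorem \ref{thm:moments}). We also extend the lower bound of \cite{BGLWZ18} to small $\delta$ and to these moments, showing that \req{eq:window-space} is optimal for every fixed $0\leq p<1$ (Theorem \ref{thm:lower}).

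For deletions, we use
\begin{equation}\label{eq:turnstile-space}
O\left(\eps^{-2}\log(1/\delta)\log n\log\log M\right)
\end{equation}
bits (Theorem \ref{thm:turnstile}). For constant $\delta$, this matches \cite{WY19}.

As an example, let $\delta$ be constant, let $\eps$ be a small inverse power of $n$, and let $M$ be polynomial in $n$. The previous space was then of order $\eps^{-2}\log^2n$ in both models. We get $\eps^{-2}\log n$ for sliding windows and $\eps^{-2}\log n\log\log n$ for deletions.

\paragraph{Implementation}
The space bounds hold in the worst case. All hash functions are polynomials over a finite field, and their coefficients are counted. We have optimized neither constants nor time. For distinct keys, an operation takes time polynomial in $1/\eps$, $\log(1/\delta)$, and $\log n$, and with deletions also in $\log M$. The algorithm of \cite{KNW10} has constant update time, and we leave open whether that can be combined with \req{eq:turnstile-space}.

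\paragraph{Techniques}
To see where a factor $\log(1/\eps)$ comes from, consider the following scheme of Bar-Yossef et al.~\cite{BJKST02}. We have $k\approx\eps^{-2}$ cells. Each cell samples keys at a rate of about $1/D$ and reports whether it sampled any key from the set. The fraction of occupied cells then determines $D$. With insertions only, a cell is one bit. With deletions it needs a fingerprint, which may vanish by accident. With a sliding window it needs a timestamp, which has to be rounded. Both kinds of error are systematic, so averaging over the cells does not remove them. Pushing them below $\eps$ takes $\log(1/\eps)$ bits in a cell.

We give this precision to very few cells. Layer $j$ covers only $k/2^j$ of the cells and has a systematic error of about $16^{-j}$. It is used only to estimate what layer $j-1$ got wrong. This quantity is so small that the reduced number of cells suffices, and the total space is dominated by layer $0$. Such telescoping estimators are known from multilevel Monte Carlo \cite{Hei01,Gil08}. Assigning different precisions to different terms of a sum is also the idea of precision sampling \cite{AKO11}.

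For sliding windows there is a further obstacle. To keep timestamps short, we must round them to points in time that are chosen from the current contents of the cells. Every estimate is therefore made at a threshold that depends on all the hash values, and these have only limited independence. Thorup \cite{Tho13} met this difficulty with the threshold of a bottom-$k$ or priority sample. He confined the random threshold between fixed ones, split the error into layers with geometrically decreasing contributions, and took a union bound over fixed-threshold events whose probabilities also form a geometric series. We use this method twice. Its simple form selects the sampling rate without a union bound over all $\log n$ rates. Its layered form controls the rounded timestamps. In both places it matters that the method loses only a constant factor, for a logarithmic loss would cancel our gain.

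\section{Threshold cells}

This section contains what the two algorithms have in common. We assume $1/n\leq\eps\leq1/2$ and $2^{-n}\leq\delta\leq1/3$, and we write $\lg$ for $\log_2$. The stream and the query are fixed independently of the random choices. Let $X\subseteq[n]$ be the set to be counted, and let $D=|X|$.

Set $\eta=\eps/512$. Let $d$ be the smallest even integer with $6\cdot2^{-d}\leq\delta$, let $t$ be the smallest positive integer with $2^t/t!\leq\eta/4$, and let $k$ be the smallest power of two with $k\geq2^{28}d/\eta^2$. Thus $d\geq 6$ and
\[d=O(\log(1/\delta)),\qquad t=O(\log(1/\eps)),\qquad k=O(\eps^{-2}\log(1/\delta)).\]

Bellare and Rompel \cite{BR94} proved that if $d\geq4$ is even and $Y$ is a sum of $d$-independent variables in $[0,1]$, then $\Pr[|Y-\E Y|\geq A]\leq8\left((d\,\E Y+d^2)/A^2\right)^{d/2}$ for all $A>0$. Since $8\leq3^{d/2}$, it follows that
\begin{equation}\label{eq:tail}
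\Pr[|Y-\E Y|\geq A]\leq\left(6d\nu/A^2\right)^{d/2}\quad\textnormal{for any }\nu\geq\max\{\E Y,d\}.
\end{equation}

\paragraph{Cells and levels}
We have cells $c=1,\ldots,k$ and levels $i=0,\ldots,L$, where $L=\lfloor\lg n\rfloor+4$. A \emph{word} is an element of the field of size $2^b$, where $b=\max\{L,\lg k\}=O(\log n)$. We view cells and keys as field elements.

Each cell has a \emph{seed} of $\sigma$ words, where $\sigma$ depends on the application. We store $\sigma$ independent random polynomials of degree less than $d$, and the seed of cell $c$ is the list of their values at $c$. This takes $d\sigma b$ bits. Each seed is uniformly distributed, and any $d$ seeds are independent.

The first $t$ words of the seed of $c$ are the coefficients of a polynomial $g_c$, which is a $t$-independent hash function on the keys. Key $a$ \emph{hits} cell $c$ at level $i$ if the first $i$ bits of $g_c(a)$ are zero. The cell is \emph{occupied} at level $i$ if some key of $X$ hits it. Let $N_i$ be the number of occupied cells at level $i$, and let $\mu_i=\E N_i/k$. For every outcome of the random choices,
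\begin{equation}\label{eq:monotone}
N_0\geq N_1\geq\cdots\geq N_L.
\end{equation}
If $D\geq1$, we define $i_0=\lfloor\lg D\rfloor$, so that $1\leq D2^{-i_0}<2$.

\begin{lemma}\label{lem:hit}
Let $i\geq i_0$ and $q_i=1-(1-2^{-i})^D$. Then $|\mu_i-q_i|\leq\eta/4$. In particular, $\mu_{i_0}>0.62$. Moreover, a given cell is hit at level $i$ by $t$ or more keys of $X$ with probability at most $\eta/4$.
\end{lemma}
\begin{proof}
Truncate the inclusion--exclusion formula for $\mu_i$ after $t-1$ terms and after $t$ terms. These two sums are the same as with fully random hashing, so by the Bonferroni inequalities both $\mu_i$ and $q_i$ lie between them. They differ by $\binom Dt2^{-it}\leq2^t/t!\leq\eta/4$. The same expression is a union bound for the event that $t$ keys hit the cell. Finally, $q_{i_0}\geq1-1/e>0.63$.
\end{proof}

\subsection{A union bound for the level}\label{sec:level}

Our algorithms will not know $N_i$. For each level $i$, they will instead compute a rough count $\widetilde N_i$ and an estimate $\widehat\mu_i$ with the following properties. The last two are required only when $D\geq1$.
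\begin{description}
\item[(P1)] We always have $\widetilde N_i\leq N_i$.
\item[(P2)] $\Pr[\widetilde N_{i_0}<k/4]\leq2^{-d}$.
\item[(P3)] For each fixed $i\geq i_0$, we have $\Pr[|\widehat\mu_i-\mu_i|>\eta]\leq2^{-d}$.
\end{description}
If no level $i<L$ has $\widetilde N_i\geq k/4$, we return $\widehat D=0$. Otherwise we set
\[I=1+\max\{i<L\mid\widetilde N_i\geq k/4\}\qquad\textnormal{and}\qquad\widehat D=\frac{\ln(1-\widehat\mu_I)}{\ln(1-2^{-I})},\]
returning an arbitrary value if $\widehat\mu_I\geq1$.

\begin{proposition}\label{prop:level}
If (P1)--(P3) hold, then $\Pr[|\widehat D-D|>\eps D/2]\leq\delta$.
\end{proposition}
\begin{proof}
If $D=0$, then (P1) implies that we return $0$, so assume $D\geq1$. The level $I$ is random, but we can confine it using two events at fixed levels:
\begin{description}
\item[(A)] $N_{i_0+4}\geq k/4$.
\item[(B)] $\widetilde N_{i_0}<k/4$.
\end{description}
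We have $\mu_{i_0+4}\leq D2^{-i_0-4}<1/8$. By \req{eq:tail} with $\nu=k$, event (A) has probability at most $(384d/k)^{d/2}\leq2^{-d}$. Event (B) is covered by (P2). If (A) is false, then \req{eq:monotone} and (P1) give $\widetilde N_i<k/4$ for all $i\geq i_0+4$ at once. If (B) is false too, then $i_0<I\leq i_0+4$. We apply (P3) to these four levels. Except with probability $6\cdot2^{-d}\leq\delta$, we then have, using Lemma \ref{lem:hit},
\[I\geq1,\qquad 1/16\leq D2^{-I}<1,\qquad|\widehat\mu_I-q_I|\leq2\eta.\]
As $2^{-I}\leq1/2$, we get $1-q_I\geq4^{-D2^{-I}}\geq1/4$, and hence $1-\widehat\mu_I\geq1/8$. It follows that $|\ln(1-\widehat\mu_I)-\ln(1-q_I)|\leq16\eta$. On the other hand, $|\ln(1-q_I)|\geq D2^{-I}\geq1/16$. Since $D=\ln(1-q_I)/\ln(1-2^{-I})$, the relative error is at most $256\eta=\eps/2$.
\end{proof}
The remaining $\eps/2$ leaves room for computing the logarithms with $O(\log n)$ bits of precision.

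\subsection{The layers}\label{sec:layers}

At every level, \emph{layer} $j$ consists of the first $k_j$ cells. It will estimate a correction of size about $\lambda_j$ with error at most about $\eta_j$, where
\[k_j=k/2^j,\qquad\lambda_j=16^{-j},\qquad\eta_j=\eta/2^{j+6}.\]
We use the layers $j=0,\ldots,J$, where $J$ is the smallest integer with $\lambda_{J+1}\leq\eta/2$. Then $16^J<2/\eta$, so $J=O(\log(1/\eps))$ and each $k_j$ is an integer. For all $j\leq J$,
\begin{equation}\label{eq:layer-sizes}
\lambda_j>\eta/2,\qquad\eta_j<\lambda_{j+1}/2,\qquad\textnormal{and}\qquad\eta_0+\cdots+\eta_J<\eta/32.
\end{equation}
The failure probability of layer $j$ will be governed by
\[R_j=\frac{k_j\eta_j^2}{d\lambda_j}=2^{j-12}\,\frac{k\eta^2}d\geq2^{j+16}.\]
These numbers grow geometrically, so
\begin{equation}\label{eq:layer-prob}
\sum_{j=0}^J\left(2^{13}/R_j\right)^{d/2}\leq\sum_{j\geq0}2^{-(j+3)d/2}\leq2^{-d}.
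\end{equation}

\section{Deletions}

We start with deletions, which is the easier case because the level is the only random threshold. Here $X$ is the support of the vector $x$.

\begin{theorem}\label{thm:turnstile}
Let $M\geq4$. There is a turnstile algorithm using $O(\eps^{-2}\log(1/\delta)\log n\log\log M)$ bits with the following guarantee. If all coordinates of $x$ have absolute value at most $M$ at the time of the query, then with probability at least $1-\delta$ it returns the number of non-zero coordinates within a factor $1\pm\eps$.
\end{theorem}

\paragraph{Fingerprints}
As in \cite{KNW10}, we test for zero using a random linear combination modulo a random prime. The difference is that our primes are small, and that every cell and layer has its own.

Let $P$ be the smallest power of two with $P\geq32\lg M$. For each $j\leq J$, further disjoint parts of the seed of cell $c$ specify a $t$-independent function $r_{c,j}:[n]\to\{0,\ldots,31\}$ and a prime $\pi_{c,j}$, uniform among the first $P$ primes above $32$. For each level $i$, layer $j$, and cell $c\leq k_j$, we maintain the fingerprint
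\[y_{i,c,j}=\sum_{a\textnormal{ hits $c$ at level }i}r_{c,j}(a)\,x_a\ \bmod\pi_{c,j}.\]
It is linear in $x$, so it is easily updated.

The primes are of size $O(P\log P)$. A fingerprint therefore takes $O(\log\log M)$ bits, and a prime can be found from its index in the same amount of space. There are fewer than $2k$ fingerprints per level. The polynomials generating the seeds take $O(d(J+1)(t\log n+\log\log M))$ bits, which is $O(k\log n\log\log M)$. This proves the space bound.

\paragraph{The estimator}
Fix a level $i$. For $c\leq k_j$, let $Y_{c,j}$ be $1$ if $y_{i,c,j}\neq0$ while $y_{i,c,0}=\cdots=y_{i,c,j-1}=0$, and let it be $0$ otherwise. All these fingerprints are stored, since the layers are nested. We set
\[\widetilde N_i=\sum_{c\leq k}Y_{c,0}\qquad\textnormal{and}\qquad\widehat\mu_i=\sum_{j=0}^J\frac1{k_j}\sum_{c\leq k_j}Y_{c,j}.\]

\begin{proof}[Proof of Theorem \ref{thm:turnstile}]
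By Proposition \ref{prop:level}, it remains to check (P1)--(P3). An unoccupied cell has only zero fingerprints, which gives (P1).

Let $i\geq i_0$. Condition on $g_c$, and suppose that cell $c$ is hit by at least one and fewer than $t$ keys of $X$. Let $a$ be one of them. The number $x_a$ has at most $\lg M$ prime divisors, so $\pi_{c,j}$ divides it with probability at most $1/32$. If it does not, then given the coefficients of the other keys of $X$ in the cell, at most one of the $32$ equally likely values of $r_{c,j}(a)$ makes $y_{i,c,j}$ zero. Thus each fingerprint vanishes with probability at most $1/16$, independently for different $j$. By Lemma \ref{lem:hit}, the case of $t$ or more keys has probability at most $\eta/4$. For $0\leq j\leq J+1$, we conclude that
\begin{equation}\label{eq:miss}
\Pr[c\textnormal{ is occupied and }y_{i,c,0}=\cdots=y_{i,c,j-1}=0]\leq\lambda_j+\eta/4.
\end{equation}

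With $j=1$, this gives $\E\widetilde N_{i_0}\geq(0.62-1/16-\eta/4)k>k/2$. By \req{eq:tail}, the probability that $\widetilde N_{i_0}<k/4$ is at most $(96d/k)^{d/2}\leq2^{-d}$. This is (P2).

The seeds are identically distributed, so $\E\widehat\mu_i=\sum_j\E Y_{1,j}$. This is the probability that cell $1$ has a non-zero fingerprint. By \req{eq:miss} with $j=J+1$, it is within $3\eta/4$ of $\mu_i$. By \req{eq:miss} and \req{eq:layer-sizes}, we also have $\E Y_{c,j}\leq2\lambda_j$. For fixed $j$, the $Y_{c,j}$ are $d$-independent. We apply \req{eq:tail} with $\nu=2\lambda_jk_j$, which is at least $R_jd\geq d$ because $\eta_j\leq\lambda_j$. The average in layer $j$ then deviates from its mean by more than $\eta_j$ with probability at most $(12/R_j)^{d/2}$. By \req{eq:layer-prob}, the probability that this happens in any layer is at most $2^{-d}$. If it happens in none, then $|\widehat\mu_i-\mu_i|\leq3\eta/4+\eta/32<\eta$. This is (P3).
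\end{proof}

\section{Sliding windows}

We now turn to keys that expire. For use in Section \ref{sec:moments}, we allow a whole set of keys to arrive in each time step. After $T$ steps, a query names a length $w\leq\min\{T,n\}$, and $X$ is the set of keys that arrived in the last $w$ steps.

\begin{theorem}\label{thm:window}
There is an algorithm using $O(\eps^{-2}\log(1/\delta)\log n+\eps^{-1}\log^2n)$ bits which, for any given time $T$ and length $w\leq\min\{T,n\}$, returns the number of distinct keys in the last $w$ steps within a factor $1\pm\eps$ with probability at least $1-\delta$.
\end{theorem}
In particular, for a stream of length polynomial in $n$, we need only $O(\eps^{-2}\log^2n)$ bits to be correct, with high probability, at all times and for all window lengths.

\subsection{Ages and summaries}

Fix a level. The \emph{age} $A_c$ of cell $c$ is the number of steps since it was last hit at this level. It is $0$ if the cell was hit in the latest step, and $\infty$ if it was never hit. Cell $c$ is occupied if and only if $A_c<w$. We cannot afford to store the ages, so we group them into buckets, in the spirit of \cite{DGIM02,BGLWZ18}.

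A \emph{summary} of $K$ cells with \emph{capacity} $B>0$ consists of integer boundaries $0=b_0<b_1<\cdots<b_r$ and a label for each cell. The label names the bucket $[b_{\ell-1},b_\ell)$ that contains the age of the cell, or it is $\bot$ if the age is at least $b_r$. We maintain three invariants.
\begin{itemize}
\item[(a)] A bucket of length at least $2$ holds at most $B$ cells.
\item[(b)] Any two consecutive buckets together hold more than $B$ cells.
\item[(c)] We have $b_r\geq\min\{T,n\}$, and all other boundaries are below $n$.
\end{itemize}
Initially $r=0$ and all labels are $\bot$. In a time step, we add $1$ to all boundaries, create the new bucket $[0,1)$, and move the cells that are hit into it. If the last bucket now starts at $n$, we remove it and label its cells $\bot$. Finally, as long as two consecutive buckets together hold at most $B$ cells, we merge them. Old buckets only lose cells, and the new bucket has length $1$, so the invariants are restored. The value of $b_r$ is irrelevant once it exceeds $n$, so we store it as $\min\{b_r,n+1\}$.

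\begin{lemma}\label{lem:summary}
A summary has $r\leq2K/B+1$ buckets. Let $w\leq\min\{T,n\}$, and let $w'$ be the largest boundary with $w'\leq w$. Then the summary determines exactly which cells have age below $w'$, and at most $B$ cells have age in $[w',w)$.
\end{lemma}
\begin{proof}
By (b), we have $\lfloor r/2\rfloor B\leq K$. The labels tell which cells have age below any given boundary. If $w'<w$, then by (c) a bucket starts at $w'$. It ends after $w$, so its length is at least $2$, and (a) applies.
\end{proof}

\subsection{The sketch and its estimator}

The seed of a cell now consists of just $g_c$. For each level and each layer $j\leq J$, we keep a summary of the first $k_j$ cells with capacity
\[B_j=k_j\lambda_{j+1}/2.\]
By Lemma \ref{lem:summary}, this summary has $O(16^j)$ buckets, so a label takes $O(j+1)$ bits. The space for one level is
\[\sum_{j=0}^JO\left(k_j(j+1)+16^j\log n\right)=O\left(k+\eps^{-1}\log n\right).\]
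There are $O(\log n)$ levels, and the seeds take $dtb=O(k\log n)$ bits. The summaries can be updated in place, finding bucket sizes by scanning the labels. This proves the space bound of Theorem \ref{thm:window}.

Consider a query $w$ and a level $i$. Let $w_j$ be the largest boundary in summary $j$ that is at most $w$, and set $w_{-1}=0$. We use
\begin{align}
\widetilde N_i&=\#\{c\leq k\mid A_c<w_0\},\nonumber\\
\widehat\mu_i&=\sum_{j=0}^J\frac{\#\{c\leq k_j\mid A_c<w_j\}-\#\{c\leq k_j\mid A_c<w_{j-1}\}}{k_j}.\label{eq:estimator}
\end{align}
In term $j$, the first count is read from summary $j$. The second count is zero for $j=0$. For $j>0$ it is read from summary $j-1$, which covers all the cells of layer $j$. The boundaries of different summaries need not be related, and a term may be negative.

Property (P1) holds because $w_0\leq w$. By Lemma \ref{lem:summary}, we have $\widetilde N_i\geq N_i-k/32$. Since $\E N_{i_0}>0.62k$, the event $\widetilde N_{i_0}<k/4$ requires $N_{i_0}$ to deviate by more than $k/4$ from its mean. By \req{eq:tail}, this has probability at most $(96d/k)^{d/2}\leq2^{-d}$, which is (P2). It remains to prove (P3).

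\subsection{Random thresholds}

Fix the level $i$. We first express \req{eq:estimator} in terms of threshold sampling. For an integer $v\geq0$, let $G(v)=\Pr[A_c<v]$, which is the same for all cells. For the analysis only, and with independent extra randomness for each cell, draw $U_c$ uniformly from $[G(A_c),G(A_c+1))$. If $A_c=\infty$, draw it from $[G(T),1)$. The $U_c$ are $d$-independent and uniform in $[0,1)$. Simultaneously for all integers $0\leq v\leq T$, we have
\[A_c<v\iff U_c<G(v).\]
Write $\mu=\mu_i=G(w)$, and define
\[\tau_j=G(w_j)\qquad\textnormal{and}\qquad H_j(z)=\#\{c\leq k_j\mid z\leq U_c<\mu\}/k_j.\]
Then $\tau_{-1}=0$ and $0\leq\tau_j\leq\mu$. The estimator \req{eq:estimator} and Lemma \ref{lem:summary} now read
\begin{align}
\widehat\mu_i&=\sum_{j=0}^J\bigl(H_j(\tau_{j-1})-H_j(\tau_j)\bigr),\label{eq:estimator2}\\
H_j(\tau_j)&\leq\lambda_{j+1}/2.\label{eq:close}
\end{align}
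For a fixed $z\in[0,\mu]$, we have $\E H_j(z)=\mu-z$. If the $\tau_j$ were fixed, the expectation of \req{eq:estimator2} would therefore telescope to $\tau_J$. However, they depend on the entire history of the cells.

The next lemma handles all thresholds in an interval at once. It is a standard dyadic chaining argument. Chaining with limited independence has been used for tracking insertion streams in \cite{BCINWW17,Bla18}.

\begin{lemma}\label{lem:uniform}
Let $U_1,\ldots,U_K$ be $d$-independent and uniform in $[0,1)$. For an interval $Z$, define its error as
\[\mathrm{err}(Z)=\bigl|\#\{c\mid U_c\in Z\}/K-\Pr[U_1\in Z]\bigr|.\]
Let $\mu$ and $0<\gamma\leq\lambda$ be fixed, and let $R=K\gamma^2/(d\lambda)$. Then
\[\Pr\bigl[\exists z\in[\mu-\lambda,\mu]:\ \mathrm{err}([z,\mu))>\gamma\bigr]\leq\left(2^{13}/R\right)^{d/2}.\]
\end{lemma}
\begin{proof}
We may assume $R\geq4$. Let $m$ be the smallest integer with $\lambda2^{-m}\leq\gamma/2$, so that $\lambda2^{-m}>\gamma/4$. For $\ell=0,\ldots,m$, cut $[\mu-\lambda,\mu)$ into $2^\ell$ half-open pieces of equal length. A piece at depth $\ell$ is \emph{bad} if its error exceeds $\gamma_\ell=\gamma2^{-\ell/8}/25$. Note that $\sum_\ell\gamma_\ell<\gamma/2$.

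Suppose no piece is bad. If $z$ is an endpoint of a piece at depth $m$, then $[z,\mu)$ is a disjoint union of at most one piece from each depth, so its error is at most $\gamma/2$. Any other $[z,\mu)$ is sandwiched between two such intervals whose probabilities differ by at most $\gamma/2$, so its error is at most $\gamma$.

The expected number of points in a piece at depth $\ell$ is at most $\nu=K\lambda2^{-\ell}$, and $\nu\geq K\gamma/4\geq Rd/4\geq d$. By \req{eq:tail} with $A=K\gamma_\ell$, the piece is bad with probability at most $(3750\cdot2^{-3\ell/4}/R)^{d/2}$. Since $d\geq4$, the union bound over all pieces is at most
\[\sum_{\ell\geq0}2^\ell\,2^{-3\ell/2}(3750/R)^{d/2}\leq4\,(3750/R)^{d/2}\leq(2^{13}/R)^{d/2}.\qedhere\]
\end{proof}

\subsection{Adding up the layers}

\paragraph{The good event}
We call layer $j$ \emph{good} if
\begin{equation}\label{eq:good}
|H_j(z)-(\mu-z)|\leq\eta_j\qquad\textnormal{for all $z$ with }\max\{0,\mu-\lambda_j\}\leq z\leq\mu.
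\end{equation}
This event does not mention the summaries. By Lemma \ref{lem:uniform} with $K=k_j$, $\gamma=\eta_j$, and $\lambda=\lambda_j$, it fails with probability at most $(2^{13}/R_j)^{d/2}$. By \req{eq:layer-prob}, all layers are good except with probability $2^{-d}$. Assume from now on that they are.

\paragraph{Confining the thresholds}
We claim that
\begin{equation}\label{eq:confined}
\mu-\lambda_{j+1}\leq\tau_j\leq\mu\qquad\textnormal{for }j=-1,\ldots,J.
\end{equation}
This is clear for $j=-1$, since $\lambda_0=1$. For $j\geq0$, suppose that $\tau_j<z=\mu-\lambda_{j+1}$. Then $z>0$, so \req{eq:good} applies to $z$. Since $H_j$ is non-increasing, \req{eq:layer-sizes} gives
\[H_j(\tau_j)\geq H_j(z)\geq\lambda_{j+1}-\eta_j>\lambda_{j+1}/2.\]
This contradicts \req{eq:close}, and the claim follows.

\paragraph{The total error}
By \req{eq:confined}, both $\tau_{j-1}$ and $\tau_j$ lie in the range of \req{eq:good} for layer $j$. Term $j$ of \req{eq:estimator2} is therefore within $2\eta_j$ of $\tau_j-\tau_{j-1}$. These differences add up to $\tau_J$, which is within $\lambda_{J+1}$ of $\mu$. Hence
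\[|\widehat\mu_i-\mu_i|\leq\lambda_{J+1}+2\sum_{j=0}^J\eta_j\leq\eta/2+\eta/16<\eta.\]
This is (P3). Theorem \ref{thm:window} now follows from Proposition \ref{prop:level}.\qed

\subsection{Fractional moments}\label{sec:moments}

We return to streams with one key per step, and consider $F_p=\sum_af_a^p$ over the window. Cohen \cite{Coh17} reduces such concave statistics to distinct counting by replacing each arrival with a random set of new keys. Her reduction treats every arrival separately, so it also works in a window. We give the details for $F_p$.

\begin{theorem}\label{thm:moments}
For every fixed $0<p<1$, Theorem \ref{thm:window} holds with $F_p$ in place of the number of distinct keys.
\end{theorem}
\begin{proof}
Let $\Lambda=C\eps^{-2}\log(1/\delta)$ for a large constant $C$, and let $\phi_f(s)=1-\exp(-f(\Lambda/s)^{1/p})$. This function is decreasing in $s$, takes values in $[0,1]$, and satisfies
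\[\int_0^\infty\phi_f(s)\,ds=\Lambda f^p\int_0^\infty p\,v^{-p-1}(1-e^{-v})\,dv=\Gamma(1-p)\,\Lambda f^p.\]
For $f\leq n$, we have $\phi_f(s)\leq n(\Lambda/s)^{1/p}$. Since $1/p>1$, there is an integer $4\leq S\leq n^{O(1)}$ such that the integral beyond $S$ is at most $1$ for all $f\leq n$. Then $\sum_{s=1}^S\phi_f(s)$ is within $2$ of $\Gamma(1-p)\Lambda f^p$.

When key $a$ arrives, we generate each pair $(a,s)$, $s\in[S]$, independently with probability $\phi_1(s)$. The coins are fresh and are not stored. The generated pairs are passed, one at a time but within a single time step, to the algorithm of Theorem \ref{thm:window} with parameters $nS$, $\eps/4$, and $\delta/2$.

If $a$ occurs $f_a$ times in the window, then $(a,s)$ occurs in it with probability $\phi_{f_a}(s)$, independently for different pairs. The number of distinct pairs is thus a sum of independent 0-1 variables, and its mean is within $2F_0\leq2F_p$ of $\Gamma(1-p)\Lambda F_p$. Rounding the probabilities $\phi_1(s)$ to within $1/(nS)$ changes the mean by at most another $F_p$. We have $\Gamma(1-p)\geq1$, and $F_p\geq1$ for a non-empty window. For large $C$, a Chernoff bound shows that the number of distinct pairs is $(1\pm\eps/4)\Gamma(1-p)\Lambda F_p$ with probability at least $1-\delta/2$. We return its estimate divided by $\Gamma(1-p)\Lambda$.
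\end{proof}

\subsection{A matching lower bound}

We end by showing that both terms in \req{eq:window-space} are needed. For $p=0$ and constant $\delta$, this is the lower bound of \cite{BGLWZ18}, and we use the same plan of blocks with geometrically decreasing sizes. The dependence on $\delta$ comes from the majority encoding of \cite{JKS08}, used over a large alphabet as in \cite{JW13}.

\begin{theorem}\label{thm:lower}
Fix $0\leq p<1$, and let $n$ be large. Suppose that $\eps\leq(2-2^p)/27$, $\delta\leq1/3$, and $\eps^{-2}\lg(1/\delta)\leq n^{(1-p)/4}$. Consider an algorithm for keys from $[n]$ which, at any given time, estimates $F_p$ of the last $n$ arrivals within a factor $1\pm\eps$ with probability at least $1-\delta$. It uses $\Omega(\eps^{-2}\log(1/\delta)\log n+\eps^{-1}\log^2n)$ bits.
\end{theorem}
\begin{proof}
We encode independent uniform symbols from an alphabet of size $Q\geq2$ in a stream. Suppose each symbol can be guessed with error probability at most $1/3$ from the memory state, the earlier symbols, and randomness independent of the symbols. By Fano's inequality and the chain rule, the state then has $\Omega(\log Q)$ bits per symbol.

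Our streams have length $o(n)$ and use $o(n)$ keys, one of which is a special \emph{filler}. By appending fillers, the decoder can make the window start at any position of the stream. Let $\alpha=1-p$ and $m_i=2^i\lceil n^p\rceil$. The filler contributes at most $m_0$ to $F_p$.

\medskip\noindent\emph{The first term.}
Taking the median of a constant number of copies, we may assume $\delta\leq1/12$. Let $\eps'=\eps/(2-2^p)$, let $r$ be the largest odd integer with $r\leq(27\eps')^{-2}$, and set
\[Q=\lfloor1/(6\delta)\rfloor,\qquad\kappa=\lceil\ln(2/\delta)/\eps'^2\rceil,\qquad h=\lfloor(\alpha/2)\lg n\rfloor.\]
The symbols are $Z_{i,s}\in[Q]$ for $i\in[h]$ and $s\in[r]$. The encoder and decoder share independent random strings $W_{s,z}\in\{0,1\}^\kappa$ for $s\in[r]$ and $z\in[Q]$. Let $y_i$ be the bitwise majority of the $r$ strings $W_{s,Z_{i,s}}$. For $y\in\{0,1\}^\kappa$, let $S_i(y)$ be the block of the $\kappa m_i$ keys $(i,\ell,y(\ell),u)$ with $\ell\in[\kappa]$ and $u\in[m_i]$. The stream is $S_h(y_h),\ldots,S_1(y_1)$. Its length is $O(\kappa m_h)=o(n)$.

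To test whether $Z_{i,s}=z$, append $S_i(W_{s,z})$, and then append fillers until the window starts with $S_i(y_i)$. Let $\Delta$ be the Hamming distance between $y_i$ and $W_{s,z}$. Then $F_p$ equals $(2-2^p)m_i\Delta$ plus a known number, and $F_p\leq3\kappa m_i$. With probability at least $1-\delta$, we therefore learn $\Delta$ within $3\eps'\kappa$. By Hoeffding's inequality, $\Delta$ is within $\eps'\kappa$ of its mean with probability at least $1-\delta$.

If $z\neq Z_{i,s}$, this mean is $\kappa/2$. If $z=Z_{i,s}$, it is at most $\kappa/2-9\eps'\kappa$, because a majority of $r$ fair bits agrees with a given one of them with probability at least $1/2+1/(3\sqrt r)$. Each test thus errs with probability at most $2\delta$. Running all $Q$ tests from the same state, we find $Z_{i,s}$ with error probability at most $1/3$. The state has $\Omega(hr\log Q)=\Omega(\eps^{-2}\log(1/\delta)\log n)$ bits.

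\medskip\noindent\emph{The second term.}
This time let $r=\lfloor1/(9\eps)\rfloor$ and $h=\lfloor(\alpha/8)\lg n\rfloor$. For each $i=h,\ldots,1$ in turn, the stream has $r$ segments. A segment consists of $2^{4h}$ slots of length $m_h$, numbered from $0$. In one uniformly random slot $Z$ it contains $m_i$ new distinct keys, and all its other positions hold fillers. The total length is $hr2^{4h}m_h=o(n)$.

Let the window start at slot $z$ of a segment with parameter $i$. Then $F_p$ takes one of two known values, according to whether $Z\geq z$. These values differ by at least $m_i-m_0\geq m_i/2$, and both are at most $2rm_i$. A correct estimate has error at most $2\eps rm_i<m_i/4$, so it tells them apart. Given the leading bits of $Z$, one such comparison determines the next bit. Taking these bits as the symbols, we find that the state has $\Omega(h^2r)=\Omega(\eps^{-1}\log^2n)$ bits.
\end{proof}

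\end{document}
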